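\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{them}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\im}{\mathrm i}
\newcommand{\e}{\varepsilon}
\newcommand{\bk}{\mathbf k}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\und}[1]{\underline{#1}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\hi}{\mathrm{hi}}
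\newcommand{\lo}{\mathrm{lo}}

\begin{document}

\title{Maximal invariant tori of Sobolev regularity for the 1d NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The maximal invariant tori constructed so far for non integrable Hamiltonian PDEs
consist of $C^\infty$ functions, while the known almost periodic solutions of finite
regularity are built on very sparse sets of Fourier modes. We study the NLS on the
circle with a Fourier multiplier. For every $p>2$ and almost every bounded multiplier
we construct maximal invariant tori on which $|u_j|\sim|j|^{-p}$ for all $j$. For this
model and this range of exponents, this answers a question of Kuksin and Bourgain. The
same holds for multipliers decaying like $|j|^{-N}$ when $p>2+2N/5$. More generally,
any small sequence of amplitudes in $\ell^s$, $s<1/2$, whatever its support, gives an
invariant torus for most bounded multipliers. No Diophantine condition is imposed: the
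small divisors are averaged, one scale at a time, in $\ell^s$ quasi-norms.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we construct maximal invariant tori with polynomially decaying actions
for a non integrable PDE. As in \cite{Bou05,BMP23}, the model is the NLS on the circle
with external parameters,
\begin{equation}\label{NLS}\tag{$\mathrm{NLS}_V$}
\im u_t+u_{xx}-V*u+f(|u|^2)u=0,\qquad x\in\T=\R/2\pi\Z .
\end{equation}
Here $f$ is real analytic near the origin, $f(0)=0$, and $(V*u)_j=V_ju_j$; we identify
a function with the sequence $(u_j)_{j\in\Z}$ of its Fourier coefficients. Put
$\jap j=\max\{1,|j|\}$. Given $N\ge0$, we draw $V$ from
\[
\cQ_N:=\prod_{j\in\Z}\Big[-\tfrac14\jap j^{-N},\tfrac14\jap j^{-N}\Big]
\]
according to the product $\PP$ of the normalized Lebesgue measures. The case to keep in
mind is $N=0$, which is the setting of \cite{BMP23}.

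\begin{defn}[Solutions]\label{def:sol}
A solution of \eqref{NLS} is a continuous curve in $\ell^1(\Z)$ whose components are
$C^1$ and satisfy $\im\dot u_j=(j^2+V_j)u_j-(f(|u|^2)u)_j$.
\end{defn}

\noindent
A global solution in this sense is a weak solution as defined in \cite{BMP23}.

\begin{them}\label{thm:main}
Let $N\ge0$ and $p>2+\frac25N$. There is $c>0$ with the following property. For almost
every $V\in\cQ_N$ and every $\rho=2^{-k}$ with $k\ge k_0(V)$, equation \eqref{NLS} has
an invariant torus homeomorphic to $\T^\Z$, at every point of which
\begin{equation}\label{eq:maximal}
(1-\rho^c)\,\rho\jap j^{-p}\le|u_j|\le(1+\rho^c)\,\rho\jap j^{-p}
\qquad\text{for all }j\in\Z .
\end{equation}
The flow on the torus is conjugated to a translation with rationally independent
frequencies, and all its orbits are almost periodic.
\end{them}

By \eqref{eq:maximal} these solutions belong to $H^q$ exactly when $q<p-\frac12$. They
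are classical if $p>3$ and they are not classical if $p\le\frac52$. The theorem follows
from Theorem \ref{thm:kam} below, which allows arbitrary amplitudes. Let us compare it
with what is known.

\smallskip
{\it Maximal tori.}
A typical solution of the linear equation in a Sobolev space has all its Fourier modes
excited, and its actions $|u_j|^2$ decay no faster than a power. Whether the tori with
actions of order $|j|^{-M}$ survive a nonlinear perturbation was asked by Kuksin
\cite[Problem 7.1]{Kuk04} and by Bourgain \cite[Section 3]{Bou04}. The first infinite
dimensional tori for PDEs \cite{Bou96,Pos02,GX13} were limits of finite dimensional
ones and had extremely fast decaying amplitudes. Bourgain \cite{Bou05} obtained, for the
quintic \eqref{NLS}, tori which are \emph{maximal}, in the sense that each $|u_j|$ stays
comparable to a prescribed positive amplitude, in his case $e^{-c\sqrt{|j|}}$. This was
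extended to all Gevrey rates in \cite{CLSY18,BMP21}. The slowest decay reached before
the present work is, to our knowledge, that of Cong \cite{Con24}, namely
$e^{-c(\log|j|)^\sigma}$ with $\sigma>2$. All these tori lie in $C^\infty$. For $N=0$,
Theorem \ref{thm:main} gives a positive answer for every $M>4$.

\smallskip
{\it Finite regularity.}
Biasco, Massetti and Procesi \cite{BMP23} proved that for almost every $V\in\cQ_0$ there
are infinitely many classical and infinitely many non classical almost periodic
solutions. Their tori have amplitudes $O(|j|^{-p})$, $p>1$, but the excited sites must
grow faster than any polynomial. Theorem \ref{thm:main}, with $p=4$ and $p=\frac52$,
recovers their statement with tori that are maximal. For $1<p\le2$ we still need some
sparseness, but the set of squares is sparse enough. We also obtain almost periodic
solutions which belong to no $H^q$ with $q>0$ (Remark \ref{rmk:examples}).

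\smallskip
{\it Diophantine conditions.}
The results on maximal tori quoted above assume a Diophantine condition of the type
$|\omega\cdot\ell|\ge\gamma\prod_j(1+\ell_j^2\jap j^{\tau})^{-1}$. Tong and Li
\cite{TL26} have recently shown that such a condition on the linear frequencies does
not suffice for polynomial decay. For the quintic equation and any $M>3$, they exhibit a
bounded multiplier which satisfies it and for which, when the nonlinearity is small, no
trajectory keeps all its actions relatively close to $\jap j^{-M}$. Theorem
\ref{thm:main} shows that for $M>4$ the typical behaviour in $\cQ_0$ is the opposite one.

\smallskip
{\it The role of the parameters.}
For $N>0$ the high frequencies can be modulated only slightly. Gevrey tori for such
multipliers were obtained in \cite{CGP23,BCGP24}. Here the tori have finite regularity,
and if $N>10/3$ the potential may be smoother than the solution. Without any external
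parameter, infinite dimensional tori were constructed by Bernier, Gr\'ebert and Robert
\cite{BGR24}, and Lagrangian ones by Bernier and Procesi \cite{BP26}. Their amplitudes
decay super-exponentially, and they are not known to be maximal.

\smallskip
{\it What is left open.}
We do not treat the case $V=0$, nor maximal tori with $p\le2$; see Remark
\ref{rmk:half} about this threshold. Unlike \cite{BMP23}, we do not obtain a symplectic
normal form in a neighborhood of the torus, and we make no claim on linear stability.

\section{Main results}

\subsection{The linear case}
Let $a=(a_j)_{j\in\Z}$ be a summable sequence of non negative amplitudes and let
$\cS=\{j:a_j>0\}$. The map
\[
\zeta:\T^\cS\to\ell^1,\qquad \zeta_j(\theta)=a_je^{\im\theta_j},
\]
parametrizes a flat torus. When $f=0$ this torus is invariant and carries the solutions
$\zeta(\theta-\omega t)$, where $\omega_j=j^2+V_j$. We compare the perturbed torus with
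it, mode by mode, by means of the following sequences.

\begin{defn}[Profiles]
A profile of order $p>0$ is a sequence $b_j=b(\jap j)$, where
$b:[1,\infty)\to(0,\infty)$ is non increasing and $x^pb(x)$ is non decreasing.
\end{defn}

\noindent
For such a sequence and $\nu\ge1$,
\begin{equation}\label{eq:profile}
\nu\jap i\ge\jap j\quad\Longrightarrow\quad b_i\le \nu^pb_j .
\end{equation}

\subsection{The nonlinear case}
We denote by $\Lambda$ the set of finitely supported sequences of integers indexed by
$\Z$, by $e_j$ its canonical basis, and we set $|m|=\sum_j|m_j|$.

\begin{them}\label{thm:kam}
Let $0<s<\frac12$, $N\ge0$, $\kappa>\frac25$ and $p>0$. There are $\e_*,c>0$, depending
only on these numbers and on $f$, such that the following holds. Let $0<\e\le\e_*$ and
let $a$ be any non negative sequence with
\begin{equation}\label{eq:small}
\sum_{j\in\Z}\big(\jap j^{\kappa N}a_j\big)^s\le\e^s .
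\end{equation}
Then there is a Borel set $\cG\subset\cQ_N$ with $\PP(\cG)\ge1-\e^c$ and, for each
$V\in\cG$, a rationally independent $\omega\in\R^\Z$ with $|\omega_j-j^2-V_j|\le\e^c$
and a map $U:\T^\cS\to\ell^1$ such that:
\begin{itemize}
\item[i)] for every $\theta$, the curve $t\mapsto U(\theta-\omega t)$ solves \eqref{NLS};
\item[ii)] $U$ is injective and
$U(\theta)=\zeta(\theta)+\sum_{m\in\Lambda}\widehat U_me^{\im m\cdot\theta}$, with
\[
\sum_{m\in\Lambda}\big(e^{|m|}\,|\widehat U_m|_{\ell^1}\big)^s\le\e^{(1+c)s};
\]
\item[iii)] if $b$ is a profile of order $p$ and $a_j\le b_j$ for all $j$, then
\[
|U_j(\theta)-a_je^{\im\theta_j}|\le\e^cb_j\qquad\text{for all $\theta$ and all $j\in\Z$}.
\]
\end{itemize}
\end{them}

\noindent
The set $\cG$ depends on $a$. When $N=0$, condition \eqref{eq:small} does not see where
the excited modes are located.

\begin{cor}\label{cor:ae}
Let $b$ be a profile and let $\cS\subset\Z$ satisfy
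$\sum_{j\in\cS}(\jap j^{\kappa N}b_j)^s<\infty$ for some $s<\frac12$, $\kappa>\frac25$.
There is $c>0$ such that, for almost every $V\in\cQ_N$ and every $\rho=2^{-k}$ with
$k\ge k_0(V)$, equation \eqref{NLS} has an invariant torus homeomorphic to $\T^\cS$,
filled with dense almost periodic orbits, on which
\[
\big||u_j|-\rho\, b_j\mathbf 1_\cS(j)\big|\le\rho^{1+c}b_j\qquad\text{for all }j\in\Z.
\]
\end{cor}

\begin{rmk}\label{rmk:examples}
Let $N=0$. For $b_j=\jap j^{-p}$ one can take any $\cS$ having $O(x^\vartheta)$ elements
in $[-x,x]$, with $\vartheta<p/2$. This covers the squares if $p>1$, and the admissible
sets of \cite{BMP23} for every $p>0$. The choice $b_j=1/\log(e\jap j)$,
$\cS=\{2^{2^i}:i\ge0\}$ gives continuous almost periodic solutions which at no time
belong to any $H^q$ with $q>0$.
\end{rmk}

\begin{rmk}\label{rmk:half}
The exponent $\frac12$ has a heuristic explanation. A resonant monomial of size
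$\prod_ja_j^{|\ell_j|}$, coupled with the twist, produces a pendulum whose separatrix
has width $\prod_ja_j^{|\ell_j|/2}$. The sum of these widths over all orders is governed
by $\sum_j\sqrt{a_j}$. We therefore expect that for $N=0$, non polynomial $f$ and
typical frequencies the condition $p>2$ cannot be lowered, but we do not prove this.
\end{rmk}

\subsection{Strategy and plan of the paper}
With power weights, a Diophantine condition costs a fixed number of derivatives at each
KAM step. This is the obstruction described in \cite{BMP23}. It comes from treating every
divisor as if it were the worst one, and we avoid it as follows.

We reveal the binary digits of $V$ gradually. At a given step $V$ is known to lie in a
box of side $h$, and the coefficients $F_\ell$ of the perturbation are bounded by numbers
$\und F_\ell$ which depend only on the box. We pass to a random sub-box of side
$h'\ll h$. The terms with $|\omega\cdot\ell|\gtrsim h'$ are eliminated, at a cost $1/h'$
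\emph{which does not depend on $\ell$}. The other terms are kept. Each of them is kept
with probability about $h'/h$, so that, roughly,
\[
\mathbb E\sum_{\ell\text{ kept}}\und F_\ell^{\,s}\lesssim\frac{h'}{h}\sum_\ell\und F_\ell^{\,s}.
\]
In the $\ell^s$ quasi-norm the terms that are kept gain the factor $(h'/h)^{1/s}$. The
scheme needs a perturbation smaller than $h^2$, and this property is reproduced when
$s<\frac12$. Since $\ell^s$ is a convolution algebra, no regularity is lost.

Powers $s<1$ of small divisors are familiar from Anderson localization \cite{AM93}, and
they are used in \cite{TL26} to bound a single normal form step. What is new here is
their conditional use at every scale of a KAM iteration. As in Arnold's scheme
\cite{Arn63}, we shrink the neighborhood of the torus so fast that the twist becomes
perturbative. The combined use of momentum conservation and of the quadratic dispersion
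law goes back to \cite{Bou05}. Lemma \ref{lem:strip} and the use of the product topology
for measurability follow \cite{BMP23}. The Hamiltonian structure is not used; the reality
of the coefficients, that is reversibility, takes its place.

Section \ref{sec:thm1} deduces Theorem \ref{thm:main} from Theorem \ref{thm:kam}.
Sections \ref{sec:setting} and \ref{sec:proj} introduce the norms and the normal form.
The change of variables is built in Section \ref{sec:hom} and iterated in Section
\ref{sec:iter}. The averaging argument is in Section \ref{sec:measure}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:thm1}

We first prove Corollary \ref{cor:ae}. Apply Theorem \ref{thm:kam} to
$a=2^{-k}b\mathbf 1_\cS$, with $\e$ a fixed multiple of $2^{-k}$ and with the profile
$2^{-k}b$. The measures of the exceptional sets are summable in $k$. By the
Borel--Cantelli lemma, almost every $V$ belongs to finitely many of them. The estimate
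on $|u_j|$ follows from iii), after decreasing $c$. By ii), $U$ is continuous for the
product topology, hence a homeomorphism onto its image. Moreover $U(\theta-\omega t)$ is
a uniform limit of trigonometric polynomials in $t$, so it is almost periodic in
$\ell^1$. The orbits are dense by Kronecker's theorem.

If $p>2+\frac25N$, there are $\kappa>\frac25$ and $s<\frac12$ with $(p-\kappa N)s>1$.
Theorem \ref{thm:main} is then the case $\cS=\Z$, $b_j=\jap j^{-p}$. \qed

\section{Functional setting}\label{sec:setting}

From now on the data are those of Theorem \ref{thm:kam}, and $C$ denotes constants
depending only on $s,N,\kappa,p,f$.

Let $\K=\Z\times\{+,-\}$. We regard $u_{(j,+)}=u_j$ and $u_{(j,-)}=\bar u_j$ as
independent coordinates on $\ell^1(\K)$, whose norm is $|\cdot|_1$, and we write
$\partial_j,\bar\partial_j$ for the corresponding derivatives. A point is \emph{real} if
$\bar u_j$ is the conjugate of $u_j$ for all $j$. The rotation $R_\theta$ multiplies
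$u_{(j,\pm)}$ by $e^{\pm\im\theta_j}$, and $\zeta(\theta)$ now has components
$a_je^{\pm\im\theta_j}$. We put $e_{(j,\pm)}=\pm e_j$. The \emph{mass} of $m\in\Lambda$
is $\sum m_j$, its \emph{momentum} is $\pi(m)=\sum jm_j$, and
$\mathfrak q(m)=\sum j^2m_j$.

\begin{defn}[Coefficients]
A box is a product of compact intervals contained in $\cQ_N$. Given a box $B$ and $h>0$,
$\cO_B$ is the Banach algebra of \emph{real} functions on $B$ which are continuous for
the product topology and Lipschitz for the $\ell^\infty$ distance, with norm
$|g|_B=\sup|g|+h\operatorname{Lip}(g)$.
\end{defn}

Fix $1\le\sigma\le2$, $0<r<1$ and weights $w_j\ge1$ with $\sum(w_ja_j)^s<\infty$. Put
$w^m=\prod_jw_j^{|m_j|}$ and
\[
D=\big\{\zeta(\theta)+z\ :\ \sup\nolimits_j|\operatorname{Im}\theta_j|<\sigma,\ |z|_1<r\big\}.
\]
We consider families $F=(F_j)_{j\in\Z}$ of series
\[
F_j=\sum_{m\in\Lambda}\sum_{d\ge0}\sum_{\bk\in\K^d}F_{j,m,\bk}\,e^{\im m\cdot\theta}z_\bk,
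\qquad z_\bk=z_{k_1}\cdots z_{k_d},
\]
with coefficients in $\cO_B$ which are symmetric in $k_1,\dots,k_d$. We call $(m,d)$ a
\emph{block} and set
\begin{equation}\label{eq:norm}
\und F_{m,d}=\sup_{j\in\Z,\ \bk\in\K^d}|F_{j,m,\bk}|_B,\qquad
\|F\|^s=\sum_{m,d}\big(w^me^{\sigma|m|}r^d\,\und F_{m,d}\big)^s .
\end{equation}
The quantity $\|\cdot\|^s$ is subadditive and defines a complete metric. In particular
the triangle inequality for a bounded number of terms holds up to a constant $C$.

\begin{defn}[Phases and fields]
The \emph{index} of the monomial $e^{\im m\cdot\theta}z_\bk$ is
$m+e_{k_1}+\dots+e_{k_d}$. The family $F$ is a \emph{phase} if the indices of all its
monomials have zero mass and momentum. It is a \emph{field} if those of $F_j$ have mass
$1$ and momentum $j$. It is \emph{regular} if $\|F\|<\infty$ and its sum depends on
$(\theta,z)$ only through $u=\zeta(\theta)+z$.
\end{defn}

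A regular family thus consists of holomorphic functions on $D$, and it satisfies
\begin{equation}\label{eq:ward}
-\im\partial_{\theta_i}F=\big(\zeta_i\partial_i-\bar\zeta_i\bar\partial_i\big)F .
\end{equation}
Hence $u_i\partial_i-\bar u_i\bar\partial_i$ acts on it by multiplying each monomial by
the $i$-th entry of its index. Regularity is preserved under limits in norm. We denote by
$F^*$ the family obtained by exchanging $u_i$ and $\bar u_i$ for all $i$, that is by
$(\theta,z_i,\bar z_i)\mapsto(-\theta,\bar z_i,z_i)$. Since the coefficients are real,
$F^*=\overline F$ at real points. A field $Y$ is extended to $\K$ by $Y_{(j,+)}=Y_j$,
$Y_{(j,-)}=Y_j^*$. Note that
\begin{equation}\label{eq:unique}
\text{a given monomial occurs in $Y_k$ for at most one $k\in\K$.}
\end{equation}
On $D$, therefore, $|Y|_1\le2\|Y\|$ for a field and $|\phi|_\infty\le\|\phi\|$ for a
phase. Termwise estimation also gives, for $\theta,\alpha$ real and
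$|z|_1,|z'|_1\le r/2$,
\begin{equation}\label{eq:cauchy}
\big|F\big(R_\alpha(\zeta(\theta)+z')\big)-F\big(\zeta(\theta)+z\big)\big|
\le C\|F\|\Big(|\alpha|_\infty+\frac{|z-z'|_1}{r}\Big),
\end{equation}
where the left hand side is measured in $\ell^1$ for regular fields and in $\ell^\infty$
for regular phases. Products of families are taken componentwise, and we set
\[
\cL_\phi=\sum_i\phi_i\,(u_i\partial_i-\bar u_i\bar\partial_i),\qquad
\cL_Y=\sum_i(Y_i\partial_i-Y_i^*\bar\partial_i).
\]
The next two lemmas are proved in Appendix \ref{app:tech}.

\begin{lemma}\label{lem:calculus}
Let $0<\Delta\le\sigma-1$ and $r'=4^{-1/s}r/2$. Denote by $\|\cdot\|'$ and $D'$ the norm
and the domain with $\sigma-\Delta,r'$ in place of $\sigma,r$.
\begin{itemize}
\item[i)] $\|FG\|\le\|F\|\|G\|$ for any two families. If $G^1,\dots,G^d$ are fields and
$c_{j,\bk}\in\cO_B$, then
\[
\Big\|\Big(\sum_{\bk\in\K^d}c_{j,\bk}\,G^1_{k_1}\cdots G^d_{k_d}\Big)_{j}\Big\|
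\le\sup_{j,\bk}|c_{j,\bk}|_B\ \prod_{l=1}^d2^{1/s}\|G^l\| .
\]
\item[ii)] Let $F$ be a regular phase or field, $\phi$ a regular phase and $Y$ a regular
field. Then $\cL_\phi F$ and $\cL_YF$ are regular on $D'$, of the same type as $F$, and
\[
\|\cL_\phi F\|'\le C\Delta^{-1}\|\phi\|'\|F\|,\qquad
\|\cL_YF\|'\le Cr^{-1}\|Y\|'\|F\| .
\]
\item[iii)] Let $\psi=-\psi^*$ be a regular phase and $W$ a regular field, with
$\|\psi\|\le\mu$, $\|W\|\le\mu r$ and $\mu\le\Delta^{1/s}/C$. Then the field
\begin{equation}\label{eq:Phi}
\Phi_j(u)=e^{\psi_j(u)}\big(u_j+W_j(u)\big)
\end{equation}
maps $D'$ into $D$, and real points to real points. For $F$ as in ii), $F\circ\Phi$ is
regular on $D'$, of the same type as $F$, and
\[
\|F\circ\Phi-F\|'\le C\Delta^{-1/s}\mu\|F\| .
\]
\end{itemize}
\end{lemma}

Although the norm \eqref{eq:norm} contains no weight on the components, it controls
their decay.

\begin{lemma}\label{lem:pointwise}
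Let $b\ge a$ be a profile of order $p$ and $W$ a regular field. If $\theta$ is real,
$|z|_1\le r/2$ and $|z_{(i,\pm)}|\le b_i$ for all $i$, then
$|W_j(\zeta(\theta)+z)|\le Cb_j\|W\|/r$ for all $j$.
\end{lemma}

\section{Projections and normal forms}\label{sec:proj}

\begin{defn}[Systems]
A system is a triple $X=(\omega,\phi,Y)$, where $\omega_j\in\cO_B$, $\phi=\phi^*$ is a
regular phase and $Y$ is a regular field. It stands for the equations
\[
\im\dot u_j=\big(\omega_j+\phi_j(u)\big)u_j+Y_j(u)
\]
on the real points of $D$, with solutions understood as in Definition \ref{def:sol}. Its
size is $|X|=\|\phi\|+r^{-1}\|Y\|$.
\end{defn}

The term $\phi$ only rotates the angles, and it is allowed to be much larger than $Y$. It
will contain the twist.

Let $\Lambda_0$ be the set of $\ell\in\Lambda$ with zero mass and momentum. For
$\ell\in\Lambda_0$ we let $\Pi_\ell\phi$ be the sum of the monomials of index $\ell$ of a
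phase $\phi$. For a field $Y$, we let $(\Pi_\ell Y)_j$ be the sum of the monomials of
$Y_j$ of index $\ell+e_j$. In both cases we say that these monomials have \emph{label}
$\ell$. The projections preserve regularity, because they are Fourier coefficients of
$\alpha\mapsto F_j(R_\alpha u)$ on $\T^\Z$. So do the multipliers built from them, and
\begin{equation}\label{eq:mult}
\Big\|\sum_\ell\chi_\ell\,\Pi_\ell F\Big\|\le\sup_\ell|\chi_\ell|_B\ \|F\| .
\end{equation}

The part $\Pi_0Y$ cannot be eliminated. The next lemma moves its terms of order at most
one in $z$ into the frequencies and the phase. The point is that no division by $a_j$
occurs.

\begin{lemma}\label{lem:kernel}
Let $Y$ be a regular field. There are $\gamma_j\in\cO_B$ and a regular phase $g=g^*$ such
that all the monomials of $g$ have $d\ge1$, all those of
$Y^\sharp:=\Pi_0Y-(\gamma+g)u$ have $d\ge2$, and
\[
\sup_j|\gamma_j|_B+\|g\|+r^{-1}\|Y^\sharp\|\le Cr^{-1}\|Y\| .
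\]
\end{lemma}

\begin{proof}
Let $K=\Pi_0Y$, so that $K_j(R_\alpha u)=e^{\im\alpha_j}K_j(u)$, and let
$J_i=u_i\bar u_i$. Fix $i,j$ and freeze the variables of all the other sites at
$\zeta(0)$. Near $\zeta(0)$ we then have $K_j=u_jG(J_j,J_i)$ with $G$ holomorphic, or
$K_j=u_jG(J_j)$ if $i=j$. To see this, use the coordinates $(u_l,J_l)$ at a site $l$ with
$a_l>0$, and the Taylor expansion in $(u_l,\bar u_l)$ at a site with $a_l=0$. Let
$\gamma_j$ and $M_{ji}$ be the values of $G$ and $\partial G/\partial J_i$ at $\zeta(0)$.

The operator $T_l=\partial_l-\bar\partial_l$ satisfies $T_lu_l=1$ and
$T_lJ_l=\bar u_l-u_l$. Hence, at $\zeta(0)$, we have $\gamma_j=T_jK_j$ and
\begin{gather*}
a_iM_{ji}=T_j\bar\partial_iK_j,\qquad a_jM_{ji}=T_i\bar\partial_iK_j,\qquad
M_{ji}=T_jT_i\bar\partial_iK_j\qquad(i\ne j),\\
a_jM_{jj}=\tfrac12T_j\bar\partial_jK_j,\qquad
M_{jj}=\tfrac12T_j^2\bar\partial_jK_j+\tfrac13T_j\bar\partial_j^2K_j .
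\end{gather*}
The derivative of $K_j$ at $\zeta(0)$ with respect to $u_{k_1},\dots,u_{k_d}$ equals
$d!\,Y_{j,m,\bk}$, where $m=e_j-\sum_le_{k_l}$. It follows that
$|\gamma_j|_B\le C\|Y\|/r$, that $|M_{ji}|_B\le C\|Y\|/r^3$, and that
\[
|a_iM_{ji}|_B\le2\und Y_{e_i,2}+2\und Y_{e_i+2e_j,2},\qquad
|a_jM_{ji}|_B\le2\und Y_{e_j,2}+2\und Y_{e_j+2e_i,2}.
\]
The map $(i,j)\mapsto e_i+2e_j$ is injective and $w\ge1$. Therefore
\begin{equation}\label{eq:M}
\sum_i\Big(w_i\sup_j|a_iM_{ji}|_B\Big)^s+\sum_j\Big(w_j\sup_i|a_jM_{ji}|_B\Big)^s
\le C\big(r^{-2}\|Y\|\big)^s .
\end{equation}
Define
\[
g_j=\sum_iM_{ji}(J_i-a_i^2)=\sum_iM_{ji}\big(\bar\zeta_iz_i+\zeta_i\bar z_i+z_i\bar z_i\big).
\]
The first sum in \eqref{eq:M} and the bound on $M_{ji}$ give $\|g\|\le C\|Y\|/r$. By
construction $Y^\sharp$ vanishes at $\zeta(0)$ together with its first derivatives. By
equivariance the same holds at every $\zeta(\theta)$, so $Y^\sharp$ has only monomials
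with $d\ge2$. Thus $Y^\sharp_j$ is the part of $K_j$ with $d\ge2$, minus $z_jg_j$, minus
$\zeta_j\sum_iM_{ji}z_i\bar z_i$. Each of these three fields has norm at most $C\|Y\|$,
the last one by the second sum in \eqref{eq:M}.
\end{proof}

\section{Small divisors and homological equation}\label{sec:hom}

\subsection{Scales and boxes}
Fix $\beta>0$ such that
\[
4\beta\le1-2s,\qquad \frac25\cdot\frac{1+\beta/3}{1-2\beta}\le\kappa .
\]
Put $r_0=\e$ and, for $n\ge0$,
\begin{gather*}
\lambda_n=r_n^{\beta/3},\qquad r_{n+1}=\lambda_nr_n,\qquad
\eta_n=r_n^{1-\beta},\qquad h_n=r_n^{1-2\beta},\\
\sigma_n=1+2^{-n},\qquad\Delta_n=\sigma_n-\sigma_{n+1}.
\end{gather*}
Then
\begin{equation}\label{eq:scales}
\eta_n/h_{n+1}\le\lambda_n^2,\qquad \eta_{n+1}=\lambda_n^{1-\beta}\eta_n,\qquad
h_{n+1}=\lambda_n^{1-2\beta}h_n .
\end{equation}
Since $r_n=\e^{(1+\beta/3)^n}$, for given $A,\tau>0$ the inequalities
$C\Delta_n^{-A}\lambda_n^\tau\le1$ and $\sum_{l\ge n}\lambda_l^\tau\le2\lambda_n^\tau$
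hold for all $n$ if $\e_*$ is small. We use finitely many of them without further comment.

The $j$-th side of $\cQ_N$ has length $L_j=\frac12\jap j^{-N}$. Halve it as many times as
are needed to get intervals of length at most $h_n$. The products of these intervals are
the \emph{boxes of level $n$}. Up to a null set, each $V$ lies in exactly one of them,
and these boxes are nested. Conditionally on its box, $V$ is uniformly distributed in it.

A site $j$ is \emph{low} at level $n$ if $L_j\ge h_n$, and \emph{high} otherwise. The
sides of a box at the low sites have length at least $h_n/2$. We split accordingly
$|m|=|m|_\lo+|m|_\hi$. Define
\[
w_j^{(n)}=\prod_{l\ge n,\ L_j<h_l}\lambda_l^{-2/5}.
\]
If $l$ is the last level at which $j$ is high, then $w^{(0)}_j=(r_0/r_{l+1})^{2/5}$ and
$r_{l+1}=h_l^{(1+\beta/3)/(1-2\beta)}$ with $h_l>L_j$. By the choice of $\beta$ we get,
for all $j$,
\begin{equation}\label{eq:w0}
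w_j^{(0)}\le\jap j^{\kappa N}.
\end{equation}
(When $N=0$ all sites are low and all the weights equal $1$.)

On a box of level $n$, we denote by $\|\cdot\|_n$, $|\cdot|_n$, $D_n$ the norm, the size
and the domain defined by $\sigma_n,r_n,w^{(n)},h_n$. Restriction to a sub-box of level
$n+1$ does not increase the norms of the coefficients. When we pass from level $n$ to
level $n+1$, the weight of the block $(m,d)$ in \eqref{eq:norm} is multiplied by
\begin{equation}\label{eq:gain}
e^{-\Delta_n|m|}\ \lambda_n^{\,d+\frac25|m|_\hi},
\end{equation}
where ``high'' refers to level $n$.

\begin{defn}
A system $X=(\omega,\phi,Y)$ on a box of level $n$ is \emph{$n$-admissible} if
$|X|_n\le\eta_n$ and each function $\omega_j-j^2-V_j$ has sup norm and Lipschitz constant
at most $\sum_{l<n}\lambda_l$.
\end{defn}

\noindent
This sum is at most $\frac1{12}$. In particular $|\omega_j-j^2|\le\frac13$ and $\omega_j$
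is $2$-Lipschitz.

\subsection{The change of variables}
Let $X$ be $n$-admissible on $B$, and let $B'\subset B$ be a box of level $n+1$, with
center $V'$. We drop the index $n$ and write $h'=h_{n+1}$. We say that
$\ell\in\Lambda_0\setminus\{0\}$ is \emph{resonant on $B'$} if
\[
|\omega(V')\cdot\ell|\le2|\ell|h',
\]
and non resonant otherwise. The function $\omega\cdot\ell$ differs on $B'$ from its value
at $V'$ by at most $|\ell|h'$. Hence
\begin{equation}\label{eq:res}
\ell\text{ resonant}\quad\Longrightarrow\quad
|\omega\cdot\ell|\le3|\ell|h'\text{ on }B'\quad\text{and}\quad|\mathfrak q(\ell)|\le|\ell| .
\end{equation}
A non zero $\ell\in\Lambda_0$ has even length different from $2$, so $|\ell|\ge4$. If it
is non resonant, then $|\omega\cdot\ell|\ge|\ell|h'$ on $B'$ and
\begin{equation}\label{eq:nonres}
\Big|\frac1{\omega\cdot\ell}\Big|_{B'}\le\frac1{|\ell|h'}+h'\frac{2|\ell|}{(|\ell|h')^2}
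\le\frac1{h'} .
\end{equation}
We decompose $F=\Pi_0F+F^\res+F^\nr$ according to the labels, and we set
\[
\psi=\sum_{\ell\text{ non res.}}\frac{\Pi_\ell\phi}{\omega\cdot\ell},\qquad
W=\sum_{\ell\text{ non res.}}\frac{\Pi_\ell Y}{\omega\cdot\ell}.
\]
Let $\cL_\omega$ multiply each monomial by the scalar product of its index with $\omega$.
Then $\psi^*=-\psi$, and the homological equations hold:
\begin{equation}\label{eq:hom}
\cL_\omega\psi_j=\phi_j^\nr,\qquad \cL_\omega W_j-\omega_jW_j=Y_j^\nr .
\end{equation}
Let $\|\cdot\|$ be the norm of level $n$ with $(B,h)$ replaced by $(B',h')$. Let
$\|\cdot\|'$ and $D'$ be obtained from it as in Lemma \ref{lem:calculus}, with
$\Delta=\Delta_n$. By \eqref{eq:mult}, \eqref{eq:nonres} and \eqref{eq:scales},
\begin{equation}\label{eq:psiW}
\|\psi\|\le\lambda^2,\qquad\|W\|\le\lambda^2r .
\end{equation}
So Lemma \ref{lem:calculus} iii) applies, with $\mu=\lambda^2$, to the map $\Phi$ defined
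by \eqref{eq:Phi}.

\begin{lemma}\label{lem:conj}
There is a system $(\omega,\tilde\phi,\tilde Y)$ on $D'$ and $B'$ whose solutions are
mapped by $\Phi$ to solutions of $X$, and which satisfies
\[
\|\tilde\phi-\Pi_0\phi-\phi^\res\|'+r^{-1}\|\tilde Y-\Pi_0Y-Y^\res\|'
\le C\Delta^{-1/s}\lambda^2\eta .
\]
\end{lemma}

\begin{proof}
Write $\tilde\cL=\cL_{\tilde\phi}+\cL_{\tilde Y}$ and consider the following linear
equations for $(\tilde\phi,\tilde Y)$:
\begin{equation}\label{eq:linear}
\tilde\phi+\tilde\cL\psi=\phi\circ\Phi-\phi^\nr,\qquad
\tilde Y+\tilde\cL W-\tilde\phi W=e^{-\psi}\,Y\circ\Phi-Y^\nr .
\end{equation}
We measure pairs by $\|\tilde\phi\|'+r^{-1}\|\tilde Y\|'$. By Lemma \ref{lem:calculus}
i), ii) and \eqref{eq:psiW}, the left hand side is the identity plus an operator of norm
at most $C\Delta^{-1}\lambda^2$. This operator preserves the condition
$\tilde\phi^*=\tilde\phi$, because $(\tilde\cL\psi)^*=-\tilde\cL\psi^*$. By Lemma
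\ref{lem:calculus} iii), the right hand side differs from $(\phi-\phi^\nr,Y-Y^\nr)$ by at
most $C\Delta^{-1/s}\lambda^2\eta$, and its first component is $*$-invariant. A Neumann
series gives the solution and the estimate.

Let $v$ solve $(\omega,\tilde\phi,\tilde Y)$. Then $y=R_{\omega t}v$ is a $C^1$ curve in
$\ell^1$. Let $G$ be one of the functions $\psi_j,W_j$. By \eqref{eq:hom} the series
$\cL_\omega G$ converges absolutely, so $G(R_{-\omega t}y)$ has the continuous partial
derivative $-\im(\cL_\omega G)(R_{-\omega t}y)$ with respect to $t$. The chain rule gives
$\im\frac d{dt}G(v)=(\cL_\omega G+\tilde\cL G)(v)$. For $u=\Phi(v)$ we obtain, using
\eqref{eq:hom} and then \eqref{eq:linear},
\begin{align*}
\im e^{-\psi_j}\dot u_j
&=(\phi_j^\nr+\tilde\cL\psi_j)(v_j+W_j)+(\omega_j+\tilde\phi_j)v_j+\tilde Y_j
+\omega_jW_j+Y_j^\nr+\tilde\cL W_j\\
&=(\omega_j+\phi_j\circ\Phi)(v_j+W_j)+e^{-\psi_j}\,Y_j\circ\Phi .
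\end{align*}
This is the system $X$.
\end{proof}

It remains to control the resonant terms. The following proposition is the core of the
paper. It is proved in Section \ref{sec:measure}.

\begin{prop}\label{prop:markov}
Let $X$ be $n$-admissible on $B$. Outside a subset of $B$ of relative measure at most
$\lambda_n^\beta$, the point $V$ lies in a box $B'$ of level $n+1$, which we call
\emph{good}, on which
\[
\|\phi^\res\|_{n+1}\le C\lambda_n\eta_n,\qquad
\|Y^\res\|_{n+1}\le C\lambda_n^2r_n\eta_n .
\]
\end{prop}

\section{Iterative lemma and proof of Theorem \ref{thm:kam}}\label{sec:iter}

\begin{lemma}[Iterative step]\label{lem:step}
Let $X=(\omega,\phi,Y)$ be $n$-admissible on $B$ and let $B'\subset B$ be good. There is
an $(n+1)$-admissible system $X^+=(\omega^+,\phi^+,Y^+)$ on $B'$, with
$|\omega^+-\omega|_\infty\le C\eta_n$, whose solutions are mapped by
$\Phi:D_{n+1}\to D_n$ to solutions of $X$. Moreover, for every regular field $F$ of
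level $n$,
\begin{equation}\label{eq:comp}
\|F\circ\Phi-F\|_{n+1}\le\lambda_n\|F\|_n .
\end{equation}
\end{lemma}

\begin{proof}
Since $r_{n+1}\le r'$, we have $D_{n+1}\subset D'$ and $\|\cdot\|_{n+1}\le\|\cdot\|'$.
So \eqref{eq:comp} follows from Lemma \ref{lem:calculus} iii). Let $\gamma,g,Y^\sharp$ be
given by Lemma \ref{lem:kernel} applied to $Y$, and let $\phi^\circ_j$ be the constant
term of the series $\phi_j$. Define
\[
\omega^+=\omega+\phi^\circ+\gamma,\qquad
\phi^+=\tilde\phi-\phi^\circ+g,\qquad
Y^+=\tilde Y-(\gamma+g)u .
\]
These are the same equations as $(\omega,\tilde\phi,\tilde Y)$. The functions
$\omega^+_j-\omega_j$ have sup norm at most $C\eta\le\lambda$ and Lipschitz constant at
most $C\eta/h'\le\lambda$. By Lemma \ref{lem:conj},
\[
\phi^+=(\Pi_0\phi-\phi^\circ+g)+\phi^\res+E_1,\qquad Y^+=Y^\sharp+Y^\res+E_2,
\]
where $\|E_1\|'+r^{-1}\|E_2\|'\le C\Delta^{-1/s}\lambda^2\eta$. The phase
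$\Pi_0\phi-\phi^\circ+g$ has norm at most $C\eta$ at level $n$, and only blocks with
$d\ge1$. The field $Y^\sharp$ has norm at most $Cr\eta$ at level $n$, and only blocks
with $d\ge2$. By \eqref{eq:gain} they gain the factors $\lambda$ and $\lambda^2$
respectively. Together with Proposition \ref{prop:markov} and $r_{n+1}=\lambda r$, this
gives
\[
|X^+|_{n+1}\le C\Delta^{-1/s}\lambda\eta\le\lambda^{1-\beta}\eta=\eta_{n+1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kam}]
We take $c=\beta^2/4$.

\smallskip\noindent
\emph{First step (the good set).}
On each box of level $0$, \eqref{NLS} is the system
$X^0=\big((j^2+V_j)_j,\,0,\,-f(|u|^2)u\big)$. By \eqref{eq:small} and \eqref{eq:w0}, the
field $u=\zeta+z$ satisfies $\|u\|_0\le C\e$. Expanding $f$ in its Taylor series and
using Lemma \ref{lem:calculus} i), we get $\|f(|u|^2)u\|_0\le C\e^3\le r_0\eta_0$. So
$X^0$ is $0$-admissible.

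We apply Lemma \ref{lem:step} as long as the boxes containing $V$ are good. Let $\cG_n$
be the set of $V$ for which $n$ steps can be performed. It is a Borel set (Appendix
\ref{app:meas}). The system $X^n$ depends only on the box of level $n$. So Proposition
\ref{prop:markov} and Fubini's theorem give
$\PP(\cG_n\setminus\cG_{n+1})\le\lambda_n^\beta$. Hence $\cG_\infty=\bigcap_n\cG_n$ has
measure at least $1-2\lambda_0^\beta\ge1-\e^c$.

Fix $V\in\cG_\infty$. We have systems $X^n$ with frequencies $\omega^n$, and maps
$\Phi_n$ built from $\psi^n,W^n$. The frequencies converge to some $\omega$, with
\begin{equation}\label{eq:omega}
|\omega-\omega^n|_\infty\le C\eta_n .
\end{equation}
In particular $|\omega_j-j^2-V_j|\le\e^c$.

\smallskip\noindent
\emph{Second step (convergence).}
For $l\ge n$ let $\Phi^{n,l}=\Phi_n\circ\dots\circ\Phi_{l-1}$, with $\Phi^{n,n}=u$. This
is a regular field of level $l$. By \eqref{eq:comp} and induction on $l$,
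\[
\|\Phi^{n,l}\|_l\le C\e,\qquad\|\Phi^{n,l+1}-\Phi^{n,l}\|_{l+1}\le C\lambda_l\e .
\]
Look at the blocks with $d=0$. Since $\sigma_l\ge1$ and $w\ge1$, the maps
$\Phi^{n,l}\circ\zeta$ converge as $l\to\infty$, in the quasi-norm appearing in ii), to a
map $U^n$ on $\T^\cS$. We set $U=U^0$. Its distance from $\zeta$ is at most
$C\lambda_0\e\le\e^{1+c}$, which is the estimate in ii).

\smallskip\noindent
\emph{Third step (invariance).}
Fix a real $\theta$. Let $v$ be the solution of $X^n$ with $v(0)=\zeta(\theta)$; it is
given by Picard's theorem applied to $R_{\omega^nt}v$. The phase of $X^n$ is real at real
points. So, for $|t|\le1$, variation of constants gives
\[
v(t)=R_{\alpha(t)}\big(\zeta(\theta-\omega^nt)+z(t)\big),\qquad
\alpha\text{ real},\quad|\alpha|_\infty\le\eta_n,\quad|z|_1\le2r_n\eta_n .
\]
In particular $v$ stays well inside $D_n$ and exists on $[-1,1]$. The curve
$\Phi^{0,n}(v(t))$ solves \eqref{NLS}. By \eqref{eq:cauchy} it is within $C\eta_n$ of
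$\Phi^{0,n}(\zeta(\theta-\omega^nt))$. By \eqref{eq:omega} and the second step, it
therefore converges in $\ell^1$ to $U(\theta-\omega t)$, uniformly on $[-1,1]$. We can
pass to the limit in the integrated equation of each Fourier mode. Since $\theta$ is
arbitrary, i) follows.

\smallskip\noindent
\emph{Fourth step (size of each mode).}
Let $v=\zeta(\theta)+z$ be real, with $\theta$ real and $|z|_1<r_{n+1}$. Then
\[
\Phi_n(v)=\zeta(\theta+\alpha)+R_\alpha\big(z+W^n(v)\big),\qquad\alpha=-\im\psi^n(v).
\]
Here $\alpha$ is real and, by \eqref{eq:psiW}, $|\alpha|_\infty\le\lambda_n^2$ and
$|W^n(v)|_1\le2\lambda_n^2r_n$. Descending induction on $n$ gives
\begin{equation}\label{eq:descend}
\Phi^{n,l}(\zeta(\theta))=\zeta(\theta+\alpha^n)+z^n,\qquad
|\alpha^n|_\infty\le2\lambda_n^2,\qquad|z^n|_1\le4\lambda_n^2r_n ,
\end{equation}
with $\alpha^n$ and $z^n$ real. If $b\ge a$ is a profile of order $p$, the same induction
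and Lemma \ref{lem:pointwise} give
$|z^n_j|\le Cb_j\sum_{n'\ge n}\lambda_{n'}^2\le b_j$. Taking $n=0$ and letting
$l\to\infty$, we get $|U_j(\theta)-a_je^{\im\theta_j}|\le C\lambda_0^2b_j$. This proves
iii).

\smallskip\noindent
\emph{Fifth step (injectivity).}
Let $E_n$ be the closed set of real points at distance at most $r_n/4$ from the flat
torus. By \eqref{eq:descend}, $U^n$ takes values in $E_n$ and tends to $\zeta$ as
$n\to\infty$. Also $U^n=\Phi_n\circ U^{n+1}$. As $\zeta$ is injective on $\T^\cS$, it
suffices to show that $\Phi_n$ is injective on $E_{n+1}$.

If $\Phi_n(v)=\Phi_n(v')$, then $v'=R_\alpha(v+y)$, where
\[
\im\alpha=\psi^n(v)-\psi^n(v'),\qquad y=W^n(v)-R_{-\alpha}W^n(v').
\]
Put $\delta=|\alpha|_\infty+|y|_1/r_n$. By \eqref{eq:psiW}, $\delta\le C\lambda_n^2$. So
we may apply \eqref{eq:cauchy} to $\psi^n$ and $W^n$, and we find
$\delta\le C\lambda_n^2\delta$. Hence $\delta=0$ and $v=v'$.

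\smallskip\noindent
\emph{Sixth step (rational independence).}
Fix $\ell\in\Lambda\setminus\{0\}$. If $\omega\cdot\ell=0$, then
$|\omega^n\cdot\ell|\le C|\ell|\eta_n$ by \eqref{eq:omega}. For large $n$ all the sites in
the support of $\ell$ are low. By Lemma \ref{lem:strip} below, this event then has
probability at most $C|\ell|\eta_n/h_n$, which tends to zero. We obtain $\cG$ by removing
these countably many null sets from $\cG_\infty$.
\end{proof}

\section{Measure estimates}\label{sec:measure}

In this section $X=(\omega,\phi,Y)$ is $n$-admissible on $B$. We drop the index $n$, and
$\PP_B$ is the uniform probability on $B$.

\begin{lemma}\label{lem:strip}
If $\ell\in\Lambda$ satisfies $|\ell|_\lo\ge1$ and $|\ell|_\hi\le5$, then
\[
\PP_B\big(|\omega\cdot\ell|\le\delta\big)\le8\delta/h\qquad\text{for all }\delta>0 .
\]
\end{lemma}

\begin{proof}
The set in question is closed, hence measurable. Let $A$ be the set of low sites in the
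support of $\ell$, and freeze the coordinates of $V$ outside $A$. We are left with a
finite dimensional box, whose sides have length at least $h/2$. Let
$\xi=(\operatorname{sign}\ell_j)_{j\in A}$. Since $|\ell|\le6|\ell|_\lo$, the function
$\omega\cdot\ell$ increases in the direction $\xi$ with slope at least
$|\ell|_\lo-|\ell|/12\ge|\ell|_\lo/2$. So on each line $y+t\xi$ the inequality
$|\omega\cdot\ell|\le\delta$ holds for a set of $t$ of length at most $4\delta/|\ell|_\lo$.

These lines enter the box through $\#A\le|\ell|_\lo$ faces. The area of each face is at
most $2/h$ times the volume of the box. For $y$ on a face, the map $(y,t)\mapsto y+t\xi$
preserves volume. Thus the relative volume of the set is at most $8\delta/h$, and we
conclude by Fubini's theorem.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:markov}]
Call $(m,d)$ a \emph{leading block of $\phi$} if $d+\frac25|m|_\hi<1$, and a
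\emph{leading block of $Y$} if $d+\frac25|m|_\hi<2$. By \eqref{eq:gain}, the other blocks
contribute at most $\lambda\eta$ to $\|\phi^\res\|_{n+1}$ and at most $\lambda^2r\eta$ to
$\|Y^\res\|_{n+1}$, whatever the sub-box $B'$.

For $V\in B$, let $B'$ be the box of level $n+1$ containing $V$. Say that a leading block
is \emph{hit} if one of its monomials has a label which is resonant on $B'$. We claim
that, for each leading block,
\begin{equation}\label{eq:hit}
\PP_B\big((m,d)\text{ is hit}\big)\le C(|m|+2)^2\,h'/h .
\end{equation}

We first count the labels that can be resonant. For a leading block of $\phi$ we have
$d=0$, $|m|_\hi\le2$, and the only label is $m$. For a leading block of $Y$ with $d=0$ we
have $|m|_\hi\le4$, and the only label is $m-e_{\pi(m)}$. For one with $d=1$ we have
$|m|_\hi\le2$, and the labels are of the form
\[
\ell=m+e_i-e_{\pi(m)+i}\qquad\text{or}\qquad\ell=m-e_i-e_{\pi(m)-i},\qquad i\in\Z .
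\]
In the first family $\ell=m$ for all $i$ if $\pi(m)=0$. If $\pi(m)\ne0$, then
$\mathfrak q(\ell)=\mathfrak q(m)-\pi(m)^2-2i\pi(m)$ takes each value at most once. In the
second family $\mathfrak q(\ell)=\mathfrak q(m)-i^2-(\pi(m)-i)^2$ takes each value at
most twice. By \eqref{eq:res}, a resonant label has
$|\mathfrak q(\ell)|\le|\ell|\le|m|+2$. So in every case the resonant labels belong to a
set of at most $C(|m|+2)$ elements, which does not depend on $B'$.

All these labels satisfy $|\ell|_\hi\le5$. If $\ell\ne0$ and $|\ell|_\lo=0$, then
$|\ell|=4$. In that case $\ell=e_{j_1}+e_{j_2}-e_{j_3}-e_{j_4}$, with $j_1+j_2=j_3+j_4$
and $j_3\notin\{j_1,j_2\}$. Hence
\[
|\mathfrak q(\ell)|=2|j_1-j_3||j_2-j_3|\ge2,\qquad
|\omega\cdot\ell|\ge2-\tfrac43,
\]
and $\ell$ is never resonant. If $|\ell|_\lo\ge1$, then \eqref{eq:res} and Lemma
\ref{lem:strip} show that $\ell$ is resonant with probability at most $24|\ell|h'/h$.
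This proves \eqref{eq:hit}.

Now take the majorants $\und\phi_{m,d}$ and $\und Y_{m,d}$ on the \emph{large} box $B$,
so that they do not depend on $B'$. With the weights of level $n$, define
\[
\Xi=\sum_{\text{hit blocks of }\phi}
\big(w^me^{(\sigma-\Delta)|m|}r^d\,\und\phi_{m,d}\big)^s
+\sum_{\text{hit blocks of }Y}
\big(w^me^{(\sigma-\Delta)|m|}r^{d-1}\,\und Y_{m,d}\big)^s .
\]
This is a function of $B'$. We call $B'$ good if $\Xi\le(\lambda^2\eta)^s$. On a good box
the leading blocks contribute at most $\lambda^2\eta$ to $\|\phi^\res\|_{n+1}$ and at
most $\lambda^2r\eta$ to $\|Y^\res\|_{n+1}$, so the stated bounds hold.

Since $(|m|+2)^2e^{-s\Delta|m|}\le C\Delta^{-2}$, estimate \eqref{eq:hit} shows that the
mean of $\Xi$ over $B$ is at most $C\Delta^{-2}(h'/h)\,\eta^s$. By Markov's inequality and
\eqref{eq:scales},
\[
\PP_B(B'\text{ is not good})\le C\Delta^{-2}\lambda^{1-2\beta-2s}
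\le C\Delta^{-2}\lambda^{2\beta}\le\lambda^\beta .
\]
The middle inequality is the place where $s<\frac12$ is needed.
\end{proof}

\appendix

\section{Technical lemmas}\label{app:tech}

\begin{proof}[Proof of Lemma \ref{lem:calculus}]
i) Symmetrizing an array does not increase its supremum. So $\und{FG}$ is bounded by the
convolution of $\und F$ and $\und G$ over the blocks. The first inequality follows,
because the weights in \eqref{eq:norm} are submultiplicative and $x\mapsto x^s$ is
subadditive. For the second one, choose one monomial in each of the $d$ factors. By
\eqref{eq:unique} this choice determines $\bk$. Hence the majorant of the sum is bounded
by $\sup|c_{j,\bk}|_B$ times the convolution of the majorants of the families
$(G^l_k)_{k\in\K}$. Each of these families has norm at most $2^{1/s}\|G^l\|$.

\smallskip
ii) By \eqref{eq:ward}, $\cL_\phi$ multiplies a monomial of the block $(m,d)$ by a signed
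sum of at most $|m|+d$ components of $\phi$. So $\und{\cL_\phi F}$ is bounded by the
convolution of $\und\phi$ with $(|m|+d)\und F_{m,d}$. It remains to note that
$(|m|+d)e^{-\Delta|m|}2^{-d}\le C/\Delta$. Next,
\[
\cL_YF_j=\sum_{m,d}d\,e^{\im m\cdot\theta}\sum_{\bk\in\K^d}
\pm F_{j,m,\bk}\,Y_{k_1}z_{k_2}\cdots z_{k_d},
\]
where the sign is that of $k_1$. Apply i), using that the field $z$ has
$2^{1/s}\|z\|'=2^{1/s}r'\le r/2$. Both operators preserve mass and momentum, and they
take functions of $u$ to functions of $u$.

\smallskip
iii) We have $\Phi(\zeta(\theta)+z)=\zeta(\theta-\im\psi)+Z$, where $Z$ is the field
$e^\psi(z+W)$. By i), $\|e^{\pm\psi}-1\|^s\le2\mu^s$ and $\|Z-z\|'\le C\mu r$. For small
$\mu$ it follows that $2^{1/s}\|Z\|'\le4^{1/s}r'=r/2$. Since $|\psi|_\infty\le\mu<\Delta$,
the map $\Phi$ sends $D'$ into $D$. It preserves real points because $F^*=\overline F$
there. Now
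\[
F_j\circ\Phi-F_j=\sum_{m,d}e^{\im m\cdot\theta}\sum_{\bk\in\K^d}F_{j,m,\bk}
\Big((e^{m\cdot\psi}-1)Z_\bk+(Z_\bk-z_\bk)\Big).
\]
Writing $e^{m\cdot\psi}$ as a product of $|m|$ factors $e^{\pm\psi_i}$, we get
\[
\|e^{m\cdot\psi}-1\|^s\le(1+2\mu^s)^{|m|}-1\le2\mu^s|m|e^{s\Delta|m|/2},
\]
provided $2\mu^s\le s\Delta/2$. We also write $Z_\bk-z_\bk$ as a telescopic sum of $d$
terms. By i), the $s$-th power of the $\|\cdot\|'$-norm of the term $(m,d)$ is at most
\[
C\mu^s\big(w^me^{\sigma|m|}r^d\und F_{m,d}\big)^s\Big(|m|e^{-s\Delta|m|/2}+d\,2^{-sd}\Big).
\]
The last factor is at most $C/\Delta$, and we sum over the blocks. All the series converge
absolutely, so their sum is the composition of the two functions and is regular. The type
is preserved, since $\psi$ is a phase and $Z$ is a field.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:pointwise}]
Consider a monomial of $W_j$ in the block $(m,d)$. Its index has mass $1$ and momentum
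$j$. So $\nu=|m|+d\ge1$, and $\nu\jap i\ge\jap j$ for some site $i$ which either occurs in
$\bk$ or belongs to the support of $m$. By \eqref{eq:profile}, $b_i\le\nu^pb_j$.

Suppose that $i$ occurs in $\bk$. At the cost of a factor $d$ we may assume that it is the
site of $k_1$. Then $|z_{k_1}|\le\nu^pb_j$, and $k_1$ is determined by
$j,m,k_2,\dots,k_d$. These monomials therefore contribute at most
\begin{equation}\label{eq:sum}
b_j\sum_{m,\ d\ge1}d\,(|m|+d)^p\,\und W_{m,d}\,|z|_1^{d-1}\le Cb_j\|W\|/r .
\end{equation}

Suppose instead that $m_i\ne0$. Comparing coefficients in \eqref{eq:ward}, we find
\[
m_iW_{j,m,\bk}=(d+1)\,a_i\sum_{k=(i,\pm)}\pm W_{j,\,m-e_k,\,(\bk,k)},
\]
and $a_i\le\nu^pb_j$. Put $m'=m-e_k$, so that $\nu\le|m'|+d+1$. Given $j$, $m'$ and $\bk$,
at most one $k\in\K$ gives a non zero coefficient on the right, and this $k$ determines
$m$. Summing over $m'$ and $\bk$, we see that these monomials also contribute at most the
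left hand side of \eqref{eq:sum}.
\end{proof}

\section{Measurability}\label{app:meas}

The boxes of level $n$ are translates of a single box $B_n^0$ centered at the origin.
Outside a null set we can write $V=V^{(n)}+\xi$, where the center $V^{(n)}$ and
$\xi\in B_n^0$ are independent Borel functions of $V$, and $\xi$ is uniformly distributed.
We check by induction that the set of centers reached by the iteration is Borel, and that
each coefficient of $X^n$, including the frequencies, is a Borel function of
$(V^{(n)},\xi)$. This is clear for $n=0$.

Assume it at level $n$. The coefficients are continuous in $\xi$ for the product topology.
So their sup norms and Lipschitz constants can be computed on the countable set of
finitely supported $\xi$ with rational entries. (Truncation converges in the product
topology and does not increase $\ell^\infty$ distances.) The majorants are therefore Borel
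functions of $V^{(n)}$. The center $V^{(n)}$ is a Borel function of $V^{(n+1)}$, and the
resonance of a given label is a Borel condition on $V^{(n+1)}$. Hence $\Xi$ is a Borel
function of $V^{(n+1)}$, and the good centers form a Borel set. Finally, the coefficients
of $X^{n+1}$ are obtained from those of $X^n$ and from the indicator functions of the
resonances by countably many algebraic operations and limits. So they are Borel. It
follows that the sets $\cG_n$ and the limit frequencies $\omega$ are Borel as well.

\begin{thebibliography}{BCGP24}

\bibitem[AM93]{AM93} M. Aizenman, S. Molchanov, \emph{Localization at large disorder and
at extreme energies: an elementary derivation}, Comm. Math. Phys. 157 (1993), 245--278.

\bibitem[Arn63]{Arn63} V. I. Arnold, \emph{Proof of a theorem of A. N. Kolmogorov on the
invariance of quasi-periodic motions under small perturbations of the Hamiltonian},
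Russian Math. Surveys 18 (1963), no. 5, 9--36.

\bibitem[BGR24]{BGR24} J. Bernier, B. Gr\'ebert, T. Robert, \emph{Infinite dimensional
invariant tori for nonlinear Schr\"odinger equations}, arXiv:2412.11845.

\bibitem[BP26]{BP26} J. Bernier, M. Procesi, \emph{Lagrangian invariant tori for
completely resonant nonlinear Schr\"odinger equations}, arXiv:2610.26044.

\bibitem[BCGP24]{BCGP24} L. Biasco, L. Corsi, G. Gentile, M. Procesi,
\emph{Asymptotically full measure sets of almost-periodic solutions for the NLS
equation}, arXiv:2412.02648.

\bibitem[BMP21]{BMP21} L. Biasco, J. E. Massetti, M. Procesi, \emph{Almost periodic
invariant tori for the NLS on the circle}, Ann. Inst. H. Poincar\'e C Anal. Non
Lin\'eaire 38 (2021); arXiv:1903.07576.

\bibitem[BMP23]{BMP23} L. Biasco, J. E. Massetti, M. Procesi, \emph{Small amplitude weak
almost periodic solutions for the 1d NLS}, Duke Math. J. 172 (2023); arXiv:2106.00499.

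\bibitem[Bou96]{Bou96} J. Bourgain, \emph{Construction of approximative and almost
periodic solutions of perturbed linear Schr\"odinger and wave equations}, Geom. Funct.
Anal. 6 (1996), 201--230.

\bibitem[Bou04]{Bou04} J. Bourgain, \emph{Recent progress on quasi-periodic lattice
Schr\"odinger operators and Hamiltonian PDEs}, Russian Math. Surveys 59 (2004), 231--246.

\bibitem[Bou05]{Bou05} J. Bourgain, \emph{On invariant tori of full dimension for 1D
periodic NLS}, J. Funct. Anal. 229 (2005), 62--94.

\bibitem[Con24]{Con24} H. Cong, \emph{The existence of full dimensional KAM tori for
nonlinear Schr\"odinger equation}, Math. Ann. 390 (2024), 671--719.

\bibitem[CLSY18]{CLSY18} H. Cong, J. Liu, Y. Shi, X. Yuan, \emph{The stability of full
dimensional KAM tori for nonlinear Schr\"odinger equation}, J. Differential Equations 264
(2018), 4504--4563.

\bibitem[CGP23]{CGP23} L. Corsi, G. Gentile, M. Procesi, \emph{Almost-periodic solutions
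to the NLS equation with smooth convolution potentials}, preprint, 2023.

\bibitem[GX13]{GX13} J. Geng, X. Xu, \emph{Almost periodic solutions of one dimensional
Schr\"odinger equation with the external parameters}, J. Dynam. Differential Equations 25
(2013).

\bibitem[Kuk04]{Kuk04} S. B. Kuksin, \emph{Fifteen years of KAM for PDE}, Amer. Math.
Soc. Transl. Ser. 2, 212 (2004), 237--258.

\bibitem[P\"os02]{Pos02} J. P\"oschel, \emph{On the construction of almost periodic
solutions for a nonlinear Schr\"odinger equation}, Ergodic Theory Dynam. Systems 22
(2002), 1537--1549.

\bibitem[TL26]{TL26} Z. Tong, Y. Li, \emph{Nonpersistence of full-dimensional tori with
polynomial decay in nonlinear Schr\"odinger equations}, arXiv:2610.22072.

\end{thebibliography}

\end{document}
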